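\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbf{R}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\set}[1]{\{\,#1\,\}}
\let\phi\varphi
\renewcommand{\labelenumi}{\textnormal{(\alph{enumi})}}

\begin{document}

\title{Haar Systems on Groupoids with Open Range Map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A second countable locally compact groupoid has a Haar system if and
only if its range map is open. This answers a question of Williams and
proves a conjecture of Deitmar. Only the unit space is required to be
Hausdorff.
\end{abstract}
\maketitle

\section{Introduction}

Renault's construction of the $C^*$-algebra of a locally compact
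groupoid $G$ \cite{ren80} starts from a \emph{Haar system}. This is a
family $\{\lambda^u\}_{u\in G^{(0)}}$ of Radon measures such that
$\lambda^u$ has support $G^u=r^{-1}(u)$, such that
$g\cdot\lambda^{s(g)}=\lambda^{r(g)}$ for all $g\in G$, and such that
\[
  u\mapsto \int f\,d\lambda^u
\]
is continuous for every $f\in C_c(G)$. For a group, Haar's theorem
supplies the measure. For a groupoid, the existence of a Haar system
has had to be assumed. The range map of a groupoid with a Haar system
is open \cite{sed86}, and this is a real restriction, even for
transitive groupoids \cite{bun19}. Williams \cite{wil16} asked whether
it is the only one. Deitmar \cite{dei18} observed that the pair
groupoid of a compact space carrying no measure of full support is a
counterexample, and he conjectured that there is no second countable
counterexample.

The conjecture is known for several classes of groupoids. It holds for
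\'etale groupoids, for Lie groupoids \cite{pat99}, for group bundles
\cite[Lemma~1.3]{ren91}, and for transitive groupoids
\cite{sed76,wil16}. There are also permanence results. Williams
\cite{wil16} proved that if two second countable locally compact
Hausdorff groupoids are equivalent and one has a Haar system, then so
does the other. Deitmar \cite{dei18} produced a Haar system on $G$ from
Haar systems on the isotropy bundle and on the quotient of $G$ by that
bundle.

In this paper we prove the conjecture in full
(Theorem~\ref{thm-main}). In particular, the conclusion of Williams's
theorem holds with no assumption that either groupoid has a Haar
system. The proof also covers non-Hausdorff groupoids with Hausdorff
unit space. In Section~\ref{sec-examples} we show that Haar systems
extend from closed invariant sets, and that second countability is only
needed locally when the unit space is paracompact. We also give a
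compact groupoid with open range map and countable unit space which has
no Haar system, although each of its fibres carries a measure of full
support.

The proof has two parts. The first uses the covering numbers of Haar
\cite{haa33} and Weil \cite{wei40}. On a groupoid these are invariant,
continuous and nearly additive, but they cannot be normalized by
dividing by a constant. We normalize them with a weight on the unit
space, constructed by a greedy procedure. Blanchard's theorem on
continuous families of measures \cite{bla96} then yields continuous
families which are nearly invariant. A pointwise limit of these need
not be continuous, and the second part deals with this. We show that a
nearly invariant family is uniformly close to families which are as
nearly invariant as we please. To do so we adapt the averaging with a
cut-off function in \cite[Proposition~2.5]{wil16}, using the families
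from the first part in place of a Haar system. Iteration, in the manner
of Michael's proof of his selection theorem \cite{mic56}, gives a
uniformly convergent sequence with an invariant limit. (A related
selection problem, for invariant measures on compact metric spaces
varying in the Gromov--Hausdorff topology, is treated by Ishiki
\cite{ish26}. We do not use that work.)

\section{The Theorem}

A \emph{locally compact groupoid} will mean a topological groupoid $G$
in which every point has a compact Hausdorff neighborhood, and whose
unit space $X=G^{(0)}$ is Hausdorff.

\begin{thm}\label{thm-main}
  A second countable locally compact groupoid has a Haar system if and
  only if its range map is open.
\end{thm}

We use the usual conventions for the non-Hausdorff case
\cite{mw08,tu04}. Compact sets need not be Hausdorff. The space $X$ and
the fibres $G^u$ are locally compact Hausdorff. If $Y\subset G$ is open
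and Hausdorff, then functions in $C_c(Y)$ are extended by zero to $G$.
The extension need not be continuous on $G$, but it is continuous on
every Hausdorff open set containing $Y$. The continuity of a Haar
system means that $u\mapsto\lambda^u(f)$ is continuous for all such $Y$
and all $f\in C_c(Y)$. Functions are real valued, measures are
positive, and $m(f)=\int f\,dm$.

The product of two compact subsets of $G$ is compact. If $r$ is open,
then multiplication is an open map, so products of open sets are open.
If in addition $G$ is second countable and $u_j\to r(x)$, then there
are $x_j\in G^{u_j}$ with $x_j\to x$.

\subsection{Reduction to a Neighborhood of the Units}

Let $Y$ be a Hausdorff open neighborhood of $X$. We write $M(Y)$ for
the Radon measures on $Y$ with the vague topology, and $M_u(Y)$ for
those carried by $Y\cap G^u$. A \emph{system on $Y$} is a continuous
map $\beta:X\to M(Y)$ with $\beta^u\in M_u(Y)$ for all $u$. It is
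\emph{full} if $\supp\beta^u=Y\cap G^u$ for all $u$. For $f\in C_c(Y)$,
the function $u\mapsto\beta^u(f)$ vanishes off $r(\supp f)$, and so is
bounded. The following is \cite[Proposition~3.9]{bla96} applied to
$r:Y\to X$; see also \cite[Lemma~2.3]{wil16}.

\begin{lemma}[Blanchard]\label{lem-blanchard}
  If $G$ is second countable and $r$ is open, then there is a full
  system $\sigma$ on $Y$.
\end{lemma}

Note that the measures $\psi\sigma^u$ with $\psi\in C_c^+(Y)$ are dense
in $M_u(Y)$, because their closure is a convex cone containing the
point masses.

For $g\in G$, the set $gY$ is open in $G^{r(g)}$. We say that $g$
\emph{matches} $m\in M_{s(g)}(Y)$ with $m'\in M_{r(g)}(Y)$ if
$g\cdot m=m'$ on $Y\cap gY$; that is, if
\[
  \int f(gy)\,dm(y)=\int f(x)\,dm'(x)
  \quad\text{for all $f\in C_c(Y\cap gY)$.}
\]
For fixed $g$, this is a closed condition on $(m,m')$. A system $\beta$
is \emph{invariant} if every $g\in G$ matches $\beta^{s(g)}$ with
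$\beta^{r(g)}$. The next lemma needs no countability assumption.

\begin{lemma}\label{lem-glue}
  Suppose that $r$ is open and that $\beta$ is an invariant system on
  $Y$ with $u\in\supp\beta^u$ for all $u\in X$. Then $G$ has a Haar
  system $\lambda$ whose restriction to $Y$ is $\beta$.
\end{lemma}

\begin{proof}
  The sets $gY$ with $g\in G^u$ form an open cover of $G^u$. The
  measures $g\cdot\beta^{s(g)}$ on $gY$ and $h\cdot\beta^{s(h)}$ on
  $hY$ agree on the overlap, since $g^{-1}h$ matches $\beta^{s(h)}$
  with $\beta^{s(g)}$. Hence these measures are the restrictions of a
  Radon measure $\lambda^u$ on $G^u$. The family $\lambda$ is invariant
  by construction, and $\lambda^u$ has full support because $g$ is in
  the support of $g\cdot\beta^{s(g)}$.

  Using a partition of unity, we need only check continuity for
  $f\in C_c(A)$ where $A$ is open, Hausdorff, and $A^{-1}A\subset Y$.
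  For $g\in A$ we then have
  \begin{equation}\label{eq-glue}
    \lambda^{r(g)}(f)=\int f(gy)\,d\beta^{s(g)}(y).
  \end{equation}
  Let $L\subset A$ be compact, and consider $(g,y)\mapsto f(gy)$ on the
  closed set of composable pairs in $L\times Y$. It is continuous on
  the open subset where $gy\in A$. It vanishes off a compact part of
  that subset, namely the set of $(g,g^{-1}x)$ with $g\in L$ and
  $x\in G^{r(g)}\cap\supp f$. So it is continuous with compact support,
  and extends to an element of $C_c(L\times Y)$. Approximating the
  extension by sums of elementary tensors shows that \eqref{eq-glue} is
  continuous in $g\in L$, and therefore in $g\in A$. Since $r$ is open,
  $u\mapsto\lambda^u(f)$ is continuous on the open set $r(A)$. It
  vanishes off the compact subset $r(\supp f)$ of $r(A)$, so it is
  continuous on $X$.
\end{proof}

We also need a cut-off function. Neighborhoods like those in the next
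lemma are standard; compare \cite{ram90}.

\begin{lemma}\label{lem-cutoff}
  Suppose that $G$ is second countable and $r$ is open. Then $X$ has a
  symmetric open neighborhood $U$ such that $W=U^{10}$ is Hausdorff.
  Moreover, there are a symmetric set $S\subset U$ and a function
  $\phi:G\to[0,1]$ such that
  \begin{enumerate}
  \item $S\cap r^{-1}(K)$ is compact for every compact $K\subset X$;
  \item $\phi$ is continuous on $W$, vanishes off $S$, equals $1$ on a
    neighborhood of $X$, and satisfies $\phi(x^{-1})=\phi(x)$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Given open subsets of $G$ which cover $X$, choose a locally finite
  cover of $X$ by compact sets $K_i$, each contained in one of the
  given sets, say $O_i$. Then
  \[
    N=G\setminus\bigcup_i
    \Bigl(\bigl(r^{-1}(K_i)\cup s^{-1}(K_i)\bigr)\setminus O_i\Bigr)
  \]
  is an open neighborhood of $X$. If the $O_i$ are Hausdorff, then so
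  is $N$, since two points of $N$ with the same range lie in a common
  $O_i$. If $N'$ is any open neighborhood of $X$, we can instead
  arrange that $O_iO_i\subset N'$ for all $i$, and then $NN\subset N'$.
  Applying the first observation once and the second four times, and
  intersecting the result with its inverse, we obtain $U$.

  Now choose compact sets $K_i$ covering $X$ and a locally finite
  family of open sets $X_i\supset K_i$ in $X$. Take
  $\phi_i\in C_c^+(U\cap r^{-1}(X_i))$ with $\phi_i>1$ on $K_i$. Put
  $\psi=\min(1,\sum_i\phi_i)$ and $S_0=\bigcup_i\supp\phi_i$. Then
  $\phi(x)=\psi(x)\psi(x^{-1})$ and $S=S_0\cap S_0^{-1}$ will do.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
  Suppose that $\lambda$ is a Haar system and that $x$ lies in a
  Hausdorff open set $A$. Take $f\in C_c^+(A)$ with $f(x)>0$. Then
  $\set{u:\lambda^u(f)>0}$ is an open neighborhood of $r(x)$ contained
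  in $r(A)$. Hence $r$ is open. The converse follows from
  Lemma~\ref{lem-glue} and Proposition~\ref{prop-local} below.
\end{proof}

For the rest of this section, $G$ is second countable and $r$ is open.
We fix $U$, $W$, $S$ and $\phi$ as in Lemma~\ref{lem-cutoff}, fix a
metric $d$ for the topology of $W$, and put $V=U^2$. Thus
$X\subset S\subset U\subset V\subset W=V^5$, and $CS$ is compact
whenever $C$ is.

\begin{prop}\label{prop-local}
  There is an invariant system $\gamma$ on $U$ such that
  $u\in\supp\gamma^u$ for all $u\in X$.
\end{prop}

\subsection{Asymptotically Invariant Sequences}

Let $Y$ be $U$ or $V$. Choose a countable set
$\mathscr F_Y=\{f_1,f_2,\dots\}\subset C_c^+(Y)$ with the following
property: for each $f\in C_c^+(Y)$ there is an $e\in\mathscr F_Y$ such
that, for every $\eps>0$, some $f'\in\mathscr F_Y$ satisfies
$|f-f'|\le\eps e$. Then
\[
  \rho(m,m')=\sum_i2^{-i}\min\bigl(1,|m(f_i)-m'(f_i)|\bigr)
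\]
is a complete metric for $M(Y)$. Hence the systems on $Y$ form a
complete metric space under
$\rho(\beta,\gamma)=\sup_u\rho(\beta^u,\gamma^u)$. A sequence of
measures which is bounded on each compact set has a convergent
subsequence. If $u_j\to u$, then any limit of measures
$m_j\in M_{u_j}(Y)$ is in $M_u(Y)$.

\begin{lemma}\label{lem-conv}
  Suppose that $u_j\to u$ and that $m_j\in M_{u_j}(Y)$ converge to $m$.
  Let $T_j\in C_c(Y\cap G^{u_j})$ and $T\in C_c(Y\cap G^u)$ all vanish
  off one compact subset of $Y$. Suppose that $T_j(x_j)\to T(x)$
  whenever, along some subsequence, $x_j\in Y\cap G^{u_j}$ converges to
  $x\in Y$. Then $m_j(T_j)\to m(T)$.
\end{lemma}

\begin{proof}
  Extend $T$ to $\tilde T\in C_c(Y)$. The functions $T_j-\tilde T$ on
  $Y\cap G^{u_j}$ vanish off one compact set $C\subset Y$, and by
  compactness their supremum norms tend to $0$. Since $m_j(C)$ is
  bounded and $m_j(\tilde T)\to m(T)$, the result follows.
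\end{proof}

A sequence $(\beta_n)$ of systems on $Y$ is \emph{bounded} if
$\sup_{n,u}\beta_n^u(C)<\infty$ for each compact $C\subset Y$. We call
it \emph{asymptotically invariant} if it is bounded and if, whenever
\[
  n_j\to\infty,\qquad g_j\to g\ \text{in $G$},\qquad
  \beta_{n_j}^{s(g_j)}\to m,\qquad \beta_{n_j}^{r(g_j)}\to m',
\]
the element $g$ matches $m$ with $m'$. The first half of the proof of
Proposition~\ref{prop-local} is the following.

\begin{prop}\label{prop-asymp}
  There is an asymptotically invariant sequence $(\alpha_n)$ of systems
  on $V$ with the following property. If $n_j\to\infty$, $u_j\to u$ and
  $\alpha_{n_j}^{u_j}\to a$, then
  \begin{equation}\label{eq-lower}
    \int\phi(h^{-1}x)\,da(h)\ge\tfrac12
    \quad\text{for all $x\in U\cap G^u$.}
  \end{equation}
\end{prop}

We construct the $\alpha_n$ from covering numbers. Let
\[
  \theta_n(x)=\phi(x)\max\bigl(0,\,1-n\,d(x,s(x))\bigr)
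\]
on $W$, and let $\theta_n=0$ elsewhere. For a nonnegative function $f$
on $G^u$ (or on $G$), define
\[
  J_n^u(f)=\inf\Bigl\{\,\sum_k c_k:
  f(x)\le\sum_k c_k\theta_n(h_k^{-1}x)\text{ for all $x\in G^u$}\,\Bigr\}.
\]
Here the sums are finite, $c_k\ge0$, $h_k\in G^u$, and
$\inf\emptyset=\infty$. The functional $J_n^u$ is monotone, subadditive
and positively homogeneous, and
\begin{equation}\label{eq-J}
  J_n^{r(g)}(f)=J_n^{s(g)}\bigl(f(g\,\cdot)\bigr),
  \qquad J_n^u(f)\ge\sup_{G^u}f .
\end{equation}

\begin{lemma}\label{lem-cover}
  Fix $n$. If $C\subset G$ is compact, then
  $\sup_uJ_n^u(1_C)<\infty$. If $f\in C_c^+(V)$, then
  $u\mapsto J_n^u(f)$ is continuous.
\end{lemma}

\begin{proof}
  We drop the subscript $n$. Cover $C$ by finitely many open sets $A$
  such that $\theta>1/2$ on $A^{-1}A$. If $h\in A\cap G^u$, then
  $1_A\le2\theta(h^{-1}\cdot)$ on $G^u$. So $J^u(1_A)\le2$ for all $u$,
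  and the first assertion follows.

  For the second, let $C=\supp f$, $E=CS$ and $L=\sup_uJ^u(1_C)$. Then
  $E$ is compact and $C\subset E\subset U^3$. Choose compact
  neighborhoods $C'\subset V$ of $C$ and $E'\subset U^3$ of $E$. Since
  $U^5\subset W$, the function $\theta(h^{-1}x)$ is continuous on the
  compact set $\set{(h,x)\in E'\times C':r(h)=r(x)}$. Given $\eps>0$,
  choose $\eta>0$ so that this function and $f|_{C'}$ change by at most
  $\eps$ when each variable moves by less than $\eta$, and so that $C'$
  and $E'$ contain the $\eta$-neighborhoods of $C$ and $E$ in $W$.

  Fix $u$, and cover $E\cap G^u$ by finitely many open balls $B_i$ of
  radius $\eta/2$ centered in $G^u$. Since $r$ is open,
  \[
    O=\Bigl(\bigcap_i r(B_i)\Bigr)\setminus
    r\Bigl(E\setminus\bigcup_iB_i\Bigr)
  \]
  is an open neighborhood of $u$ (an empty intersection being $X$). If
  $v,v'\in O$, then each point of $E\cap G^v$ is at distance less than
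  $\eta$ from some point of $W\cap G^{v'}$, and vice versa.

  Suppose that $f\le\sum c_k\theta(h_k^{-1}\cdot)$ on $G^v$. Terms with
  $h_k\notin E$ vanish on $C$, so we may discard them. Choose
  $h_k'\in G^{v'}$ with $d(h_k,h_k')<\eta$. Given $x'\in C\cap G^{v'}$,
  choose $x\in G^v$ with $d(x,x')<\eta$. Then
  \[
    f(x')\le f(x)+\eps\le
    \sum c_k\theta\bigl((h_k')^{-1}x'\bigr)+\eps\Bigl(1+\sum c_k\Bigr).
  \]
  It follows that $J^{v'}(f)\le J^v(f)+\eps L(1+J^v(f))$. Since
  $J^v(f)\le L\|f\|_\infty$ and the roles of $v$ and $v'$ can be
  exchanged, this proves continuity at $u$.
\end{proof}

The bound in Lemma~\ref{lem-cover} depends on $n$. The next lemma
provides a normalization with bounds that do not.

\begin{lemma}\label{lem-weight}
  For each $n$ there is a continuous function $w:X\to[0,1]$ such that
  the functionals $I_n^u(f)=J_n^u\bigl(f\cdot(w\circ s)\bigr)$ satisfy
  \begin{enumerate}
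  \item $I_n^u(\phi)\ge1/2$ for all $u$, and
  \item $I_n^u(1_A)\le2$ for all $u$ and all sets $A$ such that
    $\phi=1$ on $A^{-1}A$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Fix $n$. For a continuous function $t\ge0$ on $X$, put
  \[
    P(t)(u)=J_n^u\bigl(\phi\cdot(t\circ s)\bigr).
  \]
  Near a given unit, we can replace $\phi$ here by
  $\phi\cdot(\chi\circ r)\in C_c^+(V)$, where $\chi\in C_c^+(X)$ equals
  $1$ near that unit. So $P(t)$ is continuous by Lemma~\ref{lem-cover}.
  The map $P$ is monotone, and $P(t)\ge t$ by \eqref{eq-J}. If $t$ has
  compact support, then so does $\phi\cdot(t\circ s)$, and $P(t)$ is
  bounded. Take a countable locally finite partition of unity in
  $C_c^+(X)$, and divide each member into sufficiently many equal
  parts. This gives a locally finite partition of unity
  $\{\delta_k\}_{k\ge1}$ with $P(\delta_k)\le1$ for all $k$. Define
  \[
    w_0=0,\qquad
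    w_k=w_{k-1}+\delta_k\max\bigl(0,\,1-P(w_{k-1})\bigr).
  \]
  The $w_k$ are continuous and increasing in $k$, and on each compact
  set they are eventually independent of $k$. So their limit
  $w:X\to[0,1]$ is continuous. Since $P(w_{k-1})\le P(w)$ for all $k$,
  \[
    P(w)\ge w\ge\sum_k\delta_k\bigl(1-P(w)\bigr)=1-P(w).
  \]
  This proves (a).

  For (b), we may assume that $\emptyset\ne A\subset G^u$. If $x\in A$,
  then $1_A\le\phi(x^{-1}\cdot)$ on $G^u$. Hence \eqref{eq-J} gives
  \begin{equation}\label{eq-greedy}
    J_n^u\bigl(1_A\cdot(t\circ s)\bigr)\le P(t)(s(x))
    \quad\text{for all $x\in A$.}
  \end{equation}
  Let $c_k=J_n^u(1_A\cdot(w_k\circ s))$. If $c_{k-1}\ge1$, then
  $P(w_{k-1})\ge1$ on $s(A)$ by \eqref{eq-greedy}. In that case
  $w_k=w_{k-1}$ on $s(A)$, and $c_k=c_{k-1}$. If $c_{k-1}<1$, then
  subadditivity and \eqref{eq-greedy} with $t=\delta_k$ give
  $c_k\le c_{k-1}+1\le2$. As $c_0=0$, we have $c_k\le2$ for all $k$.
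  Finally, $A$ lies in the compact set $xS$ for any $x\in A$, so
  $w=w_k$ on $s(A)$ for large $k$.
\end{proof}

The functionals $I_n^u$ are again monotone, subadditive and positively
homogeneous, and $u\mapsto I_n^u(f)$ is continuous for
$f\in C_c^+(V)$. Since $s(gy)=s(y)$, they are invariant:
$I_n^{r(g)}(f)=I_n^{s(g)}(f(g\,\cdot))$. Every point of $G$ has a
neighborhood $A$ as in (b), so
\begin{equation}\label{eq-bound}
  \sup_{n,u}I_n^u(1_C)<\infty\quad\text{for every compact $C\subset G$.}
\end{equation}
The classical argument shows that they are nearly additive.

\begin{lemma}\label{lem-additive}
  If $f_1,\dots,f_p\in C_c^+(V)$, then
  $\sum_iI_n^u(f_i)-I_n^u\bigl(\sum_if_i\bigr)\to0$ as $n\to\infty$,
  uniformly in $u$.
\end{lemma}

\begin{proof}
  Choose $e\in C_c^+(V)$ equal to $1$ on the supports of the $f_i$, and
  let $C=\supp e$. Given $\eps>0$, put $f=\sum_if_i+\eps e$ and
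  $q_i=f_i/f$, with $q_i=0$ where $f=0$. Then $q_i\in C_c^+(V)$ and
  $\sum_iq_i\le1$. For $h\in G$, let
  \[
    C_n(h)=\set{x\in C\cap G^{r(h)}:\theta_n(h^{-1}x)>0}.
  \]
  We claim that for large $n$, each $q_i$ varies by at most $\eps$ on
  each $C_n(h)$. If not, there are $n_j\to\infty$, $h_j\in G$, and
  $x_j,y_j\in C_{n_j}(h_j)$ converging to distinct points $x,y\in C$.
  Since $d(h_j^{-1}x_j,s(x_j))<1/n_j$, we have $h_j^{-1}x_j\to s(x)$,
  and so $h_j\to x$. Likewise $h_j\to y$. This is impossible because
  $V$ is open and Hausdorff.

  Take such an $n$, let $w$ be its weight, and suppose that
  $f\cdot(w\circ s)\le\sum_kc_k\theta_n(h_k^{-1}\cdot)$ on $G^u$. Let
  $q_{ik}$ be the supremum of $q_i$ on $C_n(h_k)$, or $0$ if that set
  is empty. Then $\sum_iq_{ik}\le1+p\eps$, and
  $f_i\cdot(w\circ s)\le\sum_kc_kq_{ik}\theta_n(h_k^{-1}\cdot)$ on
  $G^u$. Therefore
  \[
    I_n^u\Bigl(\sum_if_i\Bigr)\le\sum_iI_n^u(f_i)\le(1+p\eps)I_n^u(f)
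    \le(1+p\eps)\Bigl(I_n^u\Bigl(\sum_if_i\Bigr)+\eps I_n^u(e)\Bigr).
  \]
  Now use \eqref{eq-bound}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-asymp}]
  Write $\mathscr F_V=\{f_1,f_2,\dots\}$. By Lemma~\ref{lem-additive},
  we can pass to a subsequence of $(I_n)$ and relabel so that
  \[
    \sum_{i\le n}I_n^u(f_i)-I_n^u\Bigl(\sum_{i\le n}f_i\Bigr)<\frac1n
    \quad\text{for all $n$ and $u$.}
  \]
  Fix $n$ and $u$. The functional $f\mapsto I_n^u(\max(f,0))$ is
  sublinear on $C_c(V\cap G^u)$. By the Hahn--Banach theorem, it
  dominates a linear functional $m$ which agrees with it at
  $\sum_{i\le n}f_i$. As $m(f)\le0$ when $f\le0$, we have
  $m\in M_u(V)$. The numbers $I_n^u(f_i)-m(f_i)$, for $i\le n$, are
  nonnegative and their sum is less than $1/n$.

  Let $\sigma$ be a full system on $V$. Approximating $m$, we find
  $\psi_u\in C_c^+(V)$ such that
  \[
    |\sigma^v(\psi_uf_i)-I_n^v(f_i)|<1/n\quad\text{for $i\le n$}
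  \]
  when $v=u$. By continuity, this holds for all $v$ in a neighborhood
  $O_u$ of $u$. Let $\{\chi_k\}$ be a locally finite partition of unity
  on $X$ with $\supp\chi_k\subset O_{u_k}$. Then
  $\alpha_n^v=\sum_k\chi_k(v)\psi_{u_k}\sigma^v$ defines a system on
  $V$ with $|\alpha_n^v(f_i)-I_n^v(f_i)|<1/n$ for all $v$ and all
  $i\le n$. By \eqref{eq-bound}, the sequence $(\alpha_n)$ is bounded.
  If $|f-f'|\le\eps e$, then $|I_n^v(f)-I_n^v(f')|\le\eps I_n^v(e)$,
  and similarly for $\alpha_n^v$. So the choice of $\mathscr F_V$ gives
  \begin{equation}\label{eq-close}
    \sup_v|\alpha_n^v(f)-I_n^v(f)|\to0\quad\text{for all $f\in C_c^+(V)$.}
  \end{equation}

  To prove asymptotic invariance, suppose that $n_j\to\infty$,
  $g_j\to g$, $\alpha_{n_j}^{s(g_j)}\to m$ and
  $\alpha_{n_j}^{r(g_j)}\to m'$. We may assume that
  $V\cap gV\ne\emptyset$, so that $g\in V^2$, and that the $g_j$ lie in
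  a compact neighborhood $L\subset V^2$ of $g$. Given
  $f_0\in C_c^+(V\cap gV)$, choose $f,f'\in C_c^+(V)$ with $f'=f_0$ on
  $G^{r(g)}$ and $f=f_0(g\,\cdot)$ on $G^{s(g)}$. On $G^{s(g_j)}$, both
  $f$ and $f'(g_j\,\cdot)$ vanish off the compact set
  $C=\supp f\cup L^{-1}\supp f'\subset V^3$. If
  $y_j\in C\cap G^{s(g_j)}$ converges to $y\in C$ along a subsequence,
  then $g_jy_j\to gy\in W$. As $f$ and $f'$ are continuous on $W$, we
  get $f(y_j)-f'(g_jy_j)\to f(y)-f'(gy)=0$. Hence the supremum $\eps_j$
  of $|f-f'(g_j\,\cdot)|$ on $G^{s(g_j)}$ tends to $0$. By invariance
  and \eqref{eq-bound},
  \[
    \bigl|I_{n_j}^{s(g_j)}(f)-I_{n_j}^{r(g_j)}(f')\bigr|
    \le\eps_jI_{n_j}^{s(g_j)}(1_C)\to0 .
  \]
  Now \eqref{eq-close} gives $m(f)=m'(f')$. Thus $g$ matches $m$ with
  $m'$.

  Finally, let $a$ and $x$ be as in \eqref{eq-lower}, and choose
  $x_j\in G^{u_j}$ with $x_j\to x$. Passing to a subsequence, we can
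  assume that $\alpha_{n_j}^{s(x_j)}\to m$. Apply \eqref{eq-close} to
  $\phi\cdot(\chi\circ r)$, where $\chi\in C_c^+(X)$ equals $1$ near
  $s(x)$. By Lemma~\ref{lem-weight}(a), we get $m(\phi)\ge1/2$. Since
  $x$ matches $m$ with $a$ and $xS\subset V\cap xV$,
  \[
    \int\phi(h^{-1}x)\,da(h)=\int\phi(x^{-1}h)\,da(h)=m(\phi)\ge\tfrac12 .
    \qedhere
  \]
\end{proof}

\subsection{Averaging}

Fix $(\alpha_n)$ as in Proposition~\ref{prop-asymp}. For
$a\in M_u(V)$ and $x\in U\cap G^u$, put
\[
  D_a(x)=\max\Bigl(\frac12,\ \int\phi(h^{-1}x)\,da(h)\Bigr).
\]
Given a system $\beta$ on $U$, we average its translates against $a$ by
setting
\begin{equation}\label{eq-Phi}
  \Phi_\beta(a)(f)=\int_V\int_U\frac{f(hy)}{D_a(hy)}\,\phi(y)\,
  d\beta^{s(h)}(y)\,da(h)\quad\text{for $f\in C_c(U)$.}
\end{equation}
Here $f/D_a$ is taken to be zero off $U$. We write $F_a(h,y)$ for the
integrand in \eqref{eq-Phi}. It vanishes unless $h$ is in the compact
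set $E=(\supp f)S\subset V$ and $y$ is in the compact set
$E_1=S\cap r^{-1}(s(E))\subset U$.

\begin{lemma}\label{lem-Phi}
  Formula \eqref{eq-Phi} defines a measure $\Phi_\beta(a)\in M_u(U)$,
  and the following hold.
  \begin{enumerate}
  \item If $u_j\to u$ and $a_j\in M_{u_j}(V)$ converge to $a$, then
    $\Phi_\beta(a_j)\to\Phi_\beta(a)$.
  \item If $g$ matches $a$ with $a'$, then $g$ matches $\Phi_\beta(a)$
    with $\Phi_\beta(a')$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Let $a_j\to a$ be as in (a). Suppose that $x_j\in U\cap G^{u_j}$
  converges to $x\in U$. The functions $h\mapsto\phi(h^{-1}x_j)$ vanish
  off the compact set $\{x,x_1,x_2,\dots\}S\subset V$, and $\phi$ is
  continuous on $VU\subset W$. So Lemma~\ref{lem-conv} gives
  $D_{a_j}(x_j)\to D_a(x)$. In particular, taking $a_j=a$ shows that
  $D_a$ is continuous.

  Now suppose that $h_j\in V\cap G^{u_j}$ converges to $h\in V$. If
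  $y_j\in U\cap G^{s(h_j)}$ converges to $y\in U$, then
  $F_{a_j}(h_j,y_j)\to F_a(h,y)$. Indeed, if $hy\in U$ this follows
  from the previous paragraph. Otherwise $hy\in W\setminus U$, so
  $f(h_jy_j)\to0$, while the denominators are at least $1/2$. By
  Lemma~\ref{lem-conv} again, if $b_j\in M_{s(h_j)}(U)$ converge to
  $b'$, then
  \begin{equation}\label{eq-inner}
    \int F_{a_j}(h_j,y)\,db_j(y)\to\int F_a(h,y)\,db'(y).
  \end{equation}
  Take $b_j=\beta^{s(h_j)}$. The case $a_j=a$ shows that the inner
  integral in \eqref{eq-Phi}, as a function of $h$, is in
  $C_c(V\cap G^u)$. So $\Phi_\beta(a)$ is a well-defined positive
  functional which depends only on $f|_{G^u}$. The general case and a
  third application of Lemma~\ref{lem-conv} give (a).

  For (b), note that $xS\subset V\cap gV$ whenever $x\in U\cap gU$.
  Hence $D_{a'}(x)=D_a(g^{-1}x)$ for such $x$. Let
  $f\in C_c(U\cap gU)$, and let $T(h)$ be the inner integral in the
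  formula for $\Phi_\beta(a')(f)$. Then $T\in C_c(V\cap gV)$, and
  $T(gh)$ is the inner integral in the formula for
  $\Phi_\beta(a)(f(g\,\cdot))$. Since $g$ matches $a$ with $a'$, the
  two outer integrals agree.
\end{proof}

By Lemma~\ref{lem-Phi}(a), if $\alpha$ is a system on $V$, then
$u\mapsto\Phi_\beta(\alpha^u)$ is a system on $U$. We denote it by
$\Phi_\beta(\alpha)$.

\begin{lemma}\label{lem-improve}
  \begin{enumerate}
  \item For every system $\beta$ on $U$, the sequence
    $(\Phi_\beta(\alpha_n))_n$ is asymptotically invariant.
  \item If $(\beta_k)$ is an asymptotically invariant sequence on $U$,
    then $\rho\bigl(\Phi_{\beta_k}(\alpha_n),\beta_k\bigr)\to0$ as
    $\min(k,n)\to\infty$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  (a) The sequence is bounded because
  $|\Phi_\beta(a)(f)|\le2\|f\|_\infty\,a(E)\sup_v\beta^v(E_1)$. Suppose
  that $n_j\to\infty$ and $g_j\to g$, and that
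  $\Phi_\beta(\alpha_{n_j}^{s(g_j)})\to m$ and
  $\Phi_\beta(\alpha_{n_j}^{r(g_j)})\to m'$. Along a subsequence,
  $\alpha_{n_j}^{s(g_j)}\to a$ and $\alpha_{n_j}^{r(g_j)}\to a'$, and
  then $g$ matches $a$ with $a'$. By Lemma~\ref{lem-Phi},
  $m=\Phi_\beta(a)$ and $m'=\Phi_\beta(a')$, and $g$ matches $m$ with
  $m'$.

  (b) If the assertion fails, then there are $f\in\mathscr F_U$,
  $\eps>0$, indices $k_j,n_j\to\infty$ and units $u_j$ such that, with
  $a_j=\alpha_{n_j}^{u_j}$,
  \begin{equation}\label{eq-contra}
    \bigl|\Phi_{\beta_{k_j}}(a_j)(f)-\beta_{k_j}^{u_j}(f)\bigr|\ge\eps .
  \end{equation}
  The $u_j$ must lie in the compact set $r(\supp f)$. So we may assume
  that $u_j\to u$, $a_j\to a$ and $\beta_{k_j}^{u_j}\to b$. Define
  $T_j\in C_c(V\cap G^{u_j})$ and $T\in C_c(V\cap G^u)$ by
  \[
    T_j(h)=\int F_{a_j}(h,y)\,d\beta_{k_j}^{s(h)}(y),\qquad
    T(h)=\int\frac{f(x)}{D_a(x)}\,\phi(h^{-1}x)\,db(x).
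  \]
  All of these functions vanish off $E$. Suppose that, along a
  subsequence, $h_j\in V\cap G^{u_j}$ converges to $h\in V$. Every
  further subsequence has a subsequence along which
  $\beta_{k_j}^{s(h_j)}$ converges to some $b'$, and $h$ matches $b'$
  with $b$ by asymptotic invariance. The integrand defining $T(h)$ is
  in $C_c(U\cap hU)$. So, along that subsequence, \eqref{eq-inner}
  gives
  \[
    T_j(h_j)\to\int F_a(h,y)\,db'(y)=T(h).
  \]
  Hence $T_j(h_j)\to T(h)$, and Lemma~\ref{lem-conv} applies. By
  \eqref{eq-lower} we have $D_a(x)=\int\phi(h^{-1}x)\,da(h)$, so
  Fubini's theorem yields
  \[
    \Phi_{\beta_{k_j}}(a_j)(f)=a_j(T_j)\to a(T)
    =\int\frac{f(x)}{D_a(x)}\int\phi(h^{-1}x)\,da(h)\,db(x)=b(f).
  \]
  This contradicts \eqref{eq-contra}.
\end{proof}

\begin{lemma}\label{lem-stable}
  If $(\beta_k)$ is an asymptotically invariant sequence on $U$, then
  there are invariant systems $\gamma_k$ on $U$ with
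  $\rho(\beta_k,\gamma_k)\to0$.
\end{lemma}

\begin{proof}
  Call a system $\beta$ on $U$ \emph{$\eps$-good} if there is an
  asymptotically invariant sequence all of whose terms are within
  $\eps$ of $\beta$. For every $\eps>0$, all but finitely many terms of
  any asymptotically invariant sequence $(\beta_k)$ on $U$ are
  $\eps$-good. Indeed, by Lemma~\ref{lem-improve}, a tail of
  $(\Phi_{\beta_k}(\alpha_n))_n$ serves for $\beta_k$ when $k$ is
  large. So it suffices to show that an $\eps$-good system $\nu_0$ is
  within $2\eps$ of an invariant one.

  By what we have just seen, an $\eta$-good system is within $\eta$ of
  an $(\eta/2)$-good system. Thus there are $2^{-p}\eps$-good systems
  $\nu_p$ with $\rho(\nu_p,\nu_{p+1})\le2^{-p}\eps$ for $p\ge0$. They
  converge to a system $\gamma$ with
  $\rho(\nu_p,\gamma)\le2^{1-p}\eps$. It follows that $\gamma$ is
  $\eta$-good for every $\eta>0$.

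  Fix $g\in G$ and $\eta>0$, and take an asymptotically invariant
  sequence within $\eta$ of $\gamma$. Along a subsequence, its values
  at $s(g)$ and $r(g)$ converge to measures $m$ and $m'$. These are
  within $\eta$ of $\gamma^{s(g)}$ and $\gamma^{r(g)}$ respectively,
  and $g$ matches $m$ with $m'$. Since matching by $g$ is a closed
  condition and $\eta$ is arbitrary, $g$ matches $\gamma^{s(g)}$ with
  $\gamma^{r(g)}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-local}]
  Let $\sigma$ be a full system on $U$. By Lemmas \ref{lem-improve}(a)
  and~\ref{lem-stable}, there are invariant systems $\gamma_n$ with
  $\rho(\Phi_\sigma(\alpha_n),\gamma_n)\to0$. The sequence $(\gamma_n)$
  is bounded, so $\gamma=\sum_n2^{-n}\gamma_n$ is an invariant system
  on $U$.

  Let $u\in X$ and let $f\in C_c^+(U)$ satisfy $f(u)>0$. Along a
  subsequence, $\alpha_n^u$ converges to some $a$, and then
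  $\gamma_n^u\to\Phi_\sigma(a)$. By \eqref{eq-lower} with $x=u$, there
  is an $h\in\supp a$ with $\phi(h^{-1})>0$. Then $F_a(h,h^{-1})>0$.
  Since $\sigma$ is full, the inner integral in the formula for
  $\Phi_\sigma(a)(f)$ is positive at $h$. It is also continuous and
  nonnegative, so $\Phi_\sigma(a)(f)>0$. Hence $\gamma_n^u(f)>0$ for
  some $n$, and $\gamma^u(f)>0$. Thus $u\in\supp\gamma^u$.
\end{proof}

\section{Examples and Comments}\label{sec-examples}

\subsection{Equivalent Groupoids}

Groupoids which are equivalent in the sense of \cite{mrw87} have open
range maps. So Theorem~\ref{thm-main} contains
\cite[Theorem~2.1]{wil16}, together with its analogue for non-Hausdorff
groupoids. It also shows that every second countable locally compact
groupoid with open range map has a $C^*$-algebra. By the equivalence
theorem \cite{mrw87,mw08}, the Morita equivalence class of this algebra
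does not depend on the choice of Haar system.

\subsection{Extending Haar Systems}

A Haar system can be prescribed on any closed invariant set.

\begin{prop}\label{prop-extend}
  Let $G$ be a second countable locally compact groupoid with open
  range map, and let $Z\subset X$ be closed and invariant. Then every
  Haar system $\{\mu^u\}_{u\in Z}$ on $G|_Z$ extends to a Haar system
  on $G$.
\end{prop}

\begin{proof}
  We may assume that $Z\ne\emptyset$. We keep the notation of the
  previous section, and let $\sigma$ be a full system on $U$. The map
  $m\mapsto(m(f))_{f\in\mathscr F_U}$ identifies $M(U)$ with a closed
  convex subset of the Fr\'echet space $\R^{\N}$. The set-valued map
  $u\mapsto M_u(U)$ has nonempty closed convex values. It is lower
  semicontinuous because the continuous selections
  $u\mapsto\psi\sigma^u$ pass through a dense subset of each value. It
  remains lower semicontinuous if we replace its value at each $u\in Z$
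  by $\{\mu^u|_U\}$. Michael's theorem \cite{mic56,mic66} asserts that
  a lower semicontinuous map from a paracompact space to the nonempty
  closed convex subsets of a Fr\'echet space has a continuous
  selection. So there is a system $\beta$ on $U$ with
  $\beta^u=\mu^u|_U$ for $u\in Z$. After adding $d(u,Z)\sigma^u$, we
  may assume that $\beta$ is full.

  Let $\lambda$ be a Haar system on $G$. The function
  $p(u)=\lambda^u(\phi)$ is continuous and strictly positive, and
  $\int\phi(h^{-1}x)\,d\lambda^{r(x)}(h)=p(s(x))$. Put $t=\max(1/2,p)/p$
  and $\gamma^u=(t\circ s)\,\Phi_\beta(\lambda^u|_V)$, so that
  \[
    \gamma^u(f)=\iint\frac{f(hy)\phi(y)}{p(s(y))}\,
    d\beta^{s(h)}(y)\,d\lambda^u(h).
  \]
  By Lemma~\ref{lem-Phi}, $\gamma$ is an invariant system on $U$. If
  $f\ge0$ and $f(u)>0$, then the integrand is positive at $h=y=u$. As
  $\beta$ and $\lambda$ are full, it follows that $u\in\supp\gamma^u$.
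  If $u\in Z$, then the inner integral equals
  $\int f(x)\phi(h^{-1}x)p(s(x))^{-1}\,d\mu^u(x)$ by the invariance of
  $\mu$, and Fubini's theorem gives $\gamma^u(f)=\mu^u(f)$. The Haar
  system provided by Lemma~\ref{lem-glue} therefore agrees with $\mu$
  on $U$ over $Z$. By invariance, it extends $\mu$.
\end{proof}

\subsection{Locally Second Countable Groupoids}

Lemma~\ref{lem-glue} lets us weaken the countability hypothesis. The
following applies, for example, to all metrizable locally compact
groupoids with open range map.

\begin{prop}\label{prop-locally}
  Let $G$ be a locally compact groupoid with open range map and
  paracompact unit space. If every unit has a second countable
  neighborhood in $G$, then $G$ has a Haar system.
\end{prop}

\begin{proof}
  Write $X$ as a disjoint union of open $\sigma$-compact sets $X_i$.
  Each $X_i$ has a symmetric second countable open neighborhood $N_i$
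  in $G|_{X_i}$. Since multiplication is continuous and open,
  $H_i=\bigcup_kN_i^k$ is a second countable open subgroupoid with unit
  space $X_i$. By Theorem~\ref{thm-main} it has a Haar system, and by
  Lemma~\ref{lem-cutoff} it contains a Hausdorff open neighborhood
  $Y_i$ of $X_i$. Restricting these Haar systems gives a full system on
  the Hausdorff open set $Y=\bigcup_iY_i$. This system is invariant for
  $G$, because $Y\cap gY$ is empty unless $g$ lies in some $H_i$. Now
  apply Lemma~\ref{lem-glue}.
\end{proof}

Paracompactness cannot be omitted. Regard the tangent bundle of the
long line, for some smooth structure, as a bundle of groups. A Haar
system would amount to a continuous Riemannian metric, and the long
line is not metrizable.

Nor can we allow a non-Hausdorff unit space. Glue two copies of the
trivial group bundle $\R\times\R\to\R$ over $t\ne0$ by
$(t,x)\mapsto(t,|t|x)$. A Haar system, continuous in each copy, would
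be given by strictly positive continuous densities $c_1$ and $c_2$ on
$\R$ with $c_1(t)=|t|c_2(t)$ for $t\ne0$. There are no such functions.

\subsection{An Obstruction to Continuity}

In Deitmar's counterexample, the unit space is not metrizable and the
fibres carry no measure of full support. Excluding both of these
features does not make up for second countability.

\begin{prop}\label{prop-example}
  There is a compact Hausdorff groupoid $G$ with open range map and
  countable metrizable unit space such that every $G^u$ carries a Radon
  measure of full support, but $G$ has no Haar system.
\end{prop}

\begin{proof}
  Let $X_n$ be the finite set of functions $\{0,1\}^n\to\{0,1,2\}$, and
  let $X=\{\infty\}\cup\bigsqcup_nX_n$ be the one-point
  compactification of the disjoint union. Let $\Xi=\{0,1\}^{\N}$, and
  write $\xi|n$ for the first $n$ terms of $\xi\in\Xi$. There are
  continuum many sequences $(\mu_n)$ in which $\mu_n$ is a probability
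  measure on $X_n$. List them as $(\mu_n^\xi)_n$ with $\xi\in\Xi$. For
  each $\xi$ and $n$, let $A_{\xi,n}$ be one of the three sets
  $\set{x\in X_n:x(\xi|n)=i}$, chosen so that
  $\mu_n^\xi(A_{\xi,n})\le1/3$.

  Let $K$ be the compact group $\{\pm1\}^\Xi$. For $x\in X_n$, define
  $b(x)\in K$ by letting $b(x)_\xi=-1$ exactly when $x\in A_{\xi,n}$.
  Then
  \[
    G=\bigl(\{\infty\}\times K\times\{\infty\}\bigr)\cup
    \bigcup_n\set{(x,b(x)b(y),y):x,y\in X_n}
  \]
  is a closed subgroupoid of $X\times K\times X$, where
  $(x,k,y)(y,l,z)=(x,kl,z)$. Its unit space is $X$, and each $G^u$ is
  either finite or a copy of $K$.

  The openness of $r$ only needs checking at points
  $(\infty,k,\infty)$. If $\Xi_0\subset\Xi$ is finite and $n$ is large,
  then the words $\xi|n$ with $\xi\in\Xi_0$ are distinct, so $b(X_n)$
  projects onto $\{\pm1\}^{\Xi_0}$. Thus for each $x\in X_n$ there is a
  $y\in X_n$ such that $b(x)b(y)$ agrees with $k$ on $\Xi_0$. Hence the
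  range of any neighborhood of $(\infty,k,\infty)$ contains $X_n$ for
  all large $n$, and $r$ is open.

  Suppose that $\lambda$ is a Haar system. For $x\in X_n$, identify
  $G^x$ with $X_n$ by the source map. By invariance,
  $\lambda^x=c_n\mu_n$ for a constant $c_n>0$ and a probability measure
  $\mu_n$, neither depending on $x\in X_n$. Also, $\lambda^\infty$ is a
  Haar measure on $K$, and $c_n\to\lambda^\infty(K)>0$. Choose $\xi$
  with $\mu_n=\mu_n^\xi$ for all $n$, and define $f\in C(G)$ by
  $f(x,k,y)=k_\xi$. Then $\lambda^\infty(f)=0$, whereas
  \[
    |\lambda^x(f)|=c_n\bigl(1-2\mu_n^\xi(A_{\xi,n})\bigr)\ge c_n/3
    \quad\text{for $x\in X_n$.}
  \]
  This contradicts the continuity of $\lambda$ at $\infty$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{bla96} \'E. Blanchard, \emph{D\'eformations de
  $C^*$-alg\`ebres de Hopf}, Bull. Soc. Math. France \textbf{124}
  (1996), 141--215.

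\bibitem{bun19} M. R. Buneci, \emph{A second countable locally compact
  transitive groupoid without open range map}, Proc. Amer. Math. Soc.
  \textbf{147} (2019), 3603--3610.

\bibitem{dei18} A. Deitmar, \emph{On Haar systems for groupoids},
  Z. Anal. Anwend. \textbf{37} (2018), 269--275.

\bibitem{haa33} A. Haar, \emph{Der Massbegriff in der Theorie der
  kontinuierlichen Gruppen}, Ann. of Math. (2) \textbf{34} (1933),
  147--169.

\bibitem{ish26} Y. Ishiki, \emph{The topology of Gromov--Hausdorff
  space}, preprint (2026), arXiv:2609.09639.

\bibitem{mic56} E. Michael, \emph{Continuous selections. I}, Ann. of
  Math. (2) \textbf{63} (1956), 361--382.

\bibitem{mic66} E. Michael, \emph{A selection theorem}, Proc. Amer.
  Math. Soc. \textbf{17} (1966), 1404--1406.

\bibitem{mrw87} P. S. Muhly, J. N. Renault, and D. P. Williams,
  \emph{Equivalence and isomorphism for groupoid $C^*$-algebras},
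  J. Operator Theory \textbf{17} (1987), 3--22.

\bibitem{mw08} P. S. Muhly and D. P. Williams, \emph{Renault's
  equivalence theorem for groupoid crossed products}, NYJM Monographs,
  vol.~3, 2008.

\bibitem{pat99} A. L. T. Paterson, \emph{Groupoids, inverse semigroups,
  and their operator algebras}, Progress in Mathematics, vol.~170,
  Birkh\"auser, Boston, 1999.

\bibitem{ram90} A. Ramsay, \emph{The Mackey--Glimm dichotomy for
  foliations and other Polish groupoids}, J. Funct. Anal. \textbf{94}
  (1990), 358--374.

\bibitem{ren80} J. Renault, \emph{A groupoid approach to
  $C^*$-algebras}, Lecture Notes in Mathematics, vol.~793, Springer,
  Berlin, 1980.

\bibitem{ren91} J. Renault, \emph{The ideal structure of groupoid
  crossed product $C^*$-algebras}, J. Operator Theory \textbf{25}
  (1991), 3--36.

\bibitem{sed76} A. K. Seda, \emph{Haar measures for groupoids}, Proc.
  Roy. Irish Acad. Sect. A \textbf{76} (1976), 25--36.

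\bibitem{sed86} A. K. Seda, \emph{On the continuity of Haar measure on
  topological groupoids}, Proc. Amer. Math. Soc. \textbf{96} (1986),
  115--120.

\bibitem{tu04} J.-L. Tu, \emph{Non-Hausdorff groupoids, proper actions
  and $K$-theory}, Doc. Math. \textbf{9} (2004), 565--597.

\bibitem{wei40} A. Weil, \emph{L'int\'egration dans les groupes
  topologiques et ses applications}, Hermann, Paris, 1940.

\bibitem{wil16} D. P. Williams, \emph{Haar systems on equivalent
  groupoids}, Proc. Amer. Math. Soc. Ser. B \textbf{3} (2016), 1--8;
  arXiv:1501.04077.

\end{thebibliography}

\end{document}
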